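\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\FF}{\mathbf F}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\F}{\mathbf f}
\newcommand{\bt}{\mathbf t}
\newcommand{\I}{\mathbb I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
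\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\smallmat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\begin{document}

\title{Algebraic independence of central values in Hida families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The central $L$-values of the quadratic twists of a Hida family are interpolated by $p$-adic analytic functions of the weight. For a family without complex multiplication, and twists of root number $+1$ in a fixed local square class, we prove that the ratios of these functions are algebraically independent, jointly with the Hecke eigenvalues. We also show that any given polynomial relation among such central values holds for only $O(x)$ newforms of fixed level, root number $+1$ and weight at most $x$.
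\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $p\geq5$ be a prime, let $N\geq 1$ be prime to $p$, and let $\F=\sum\mathbf a_nq^n\in\I[[q]]$ be the Hida family of an ordinary $p$-stabilized newform on $\Gamma_0(Np)$. For every arithmetic prime $\kappa$ of even weight, the specialization $\F_\kappa$ has a twist $\F_\kappa^\dagger$ of trivial nebentypus. All but finitely many of these newforms have the same root number $w_\F$. For a newform $f$ of weight $k$, a prime $\ell$ and a fundamental discriminant $D$ (we allow $D=1$), put
\[
t_\ell(f):=\ell^{1-k/2}a_\ell(f),\qquad L_D(f):=|D|^{1/2}L(f,\chi_D,k/2).
\]
As $\kappa$ varies, the numbers $t_\ell(\F_\kappa^\dagger)$ are the values of an element $\bt_\ell\in\I$. Up to a period, the numbers $L_D(\F_\kappa^\dagger)$ are the values of an element $\cL_D\in\I$, obtained by restricting the Mazur--Kitagawa $p$-adic $L$-function to the central line.

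These elements govern big Heegner points in the definite setting. Castella and Longo \cite{CL} showed that the theta element attached by Longo and Vigni \cite{LV} to $\F$ and an imaginary quadratic field $K$ interpolates central values over $K$. At the trivial character, those values are multiples of $L_1(\F_\kappa^\dagger)L_{-D_K}(\F_\kappa^\dagger)$. Conjectures of Greenberg \cite{Gr} and of Longo--Vigni predict that $\cL_D\neq0$ unless a sign forces it to vanish. When $K$ varies, one obtains infinitely many functions of one variable, and one may ask for \emph{all} the algebraic relations among them. Within a local square class, there are none.

\begin{introthm}\label{thm:A}
Suppose that $\F$ does not have complex multiplication. Let $D_1$ be a fundamental discriminant prime to $2Np$ with $\chi_{D_1}(-N)=w_\F$. Let $\cD$ be the set of fundamental discriminants $D$ such that $D/D_1$ is a square in $\Q_v$ for all $v\mid 2Np\infty$. Then $\cL_{D_1}\neq0$, and the elements
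\[
\cL_D/\cL_{D_1}\quad(D\in\cD,\ D\neq D_1),\qquad\qquad\bt_\ell\quad(\ell\nmid 2Np)
\]
are jointly algebraically independent over $\Qb_p$.
\end{introthm}

Thus a homogeneous relation among the $L_D(\F_\kappa^\dagger)$, with coefficients that are polynomials in the Hecke eigenvalues, holds for only finitely many $\kappa$. There is no hypothesis on the residual representation. We prove Theorem~\ref{thm:A} together with a statement about all newforms of a given level.

\begin{introthm}\label{thm:B}
Let $N\geq1$, and let $S$ be a finite set of primes not dividing $2N$. Let $D_1,\dots,D_r$ be distinct fundamental discriminants prime to $2N$ whose ratios are squares in $\Q_v$ for all $v\mid2N\infty$. Let $P\in\C[T_\ell:\ell\in S][X_1,\dots,X_r]$ be nonzero and homogeneous in the $X_i$. Then only $O(x)$ newforms $f$ on $\Gamma_0(N)$ of weight at most $x$, with $f\otimes\chi_{D_1}$ of root number $+1$, satisfy
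\[
P\bigl((t_\ell(f))_{\ell\in S};L_{D_1}(f),\dots,L_{D_r}(f)\bigr)=0.
\]
\end{introthm}

The total number of newforms of level $N$ and weight at most $x$ has order $x^2$. In Section~\ref{sec:main} we deduce that Fourier coefficients of eigenforms of half-integral weight obey no algebraic relation, and that Heegner points over distinct fields obey no fixed Hecke relation along a Hida family.

We know of no earlier algebraic independence theorem for these central values. The case $P=X_1$ of Theorem~\ref{thm:B} is a nonvanishing statement, for which moment methods give a positive proportion of the forms \cite{IS}. The corresponding case of Theorem~\ref{thm:A} is Greenberg's conjecture in sign $+1$; see \cite{Ho,PS,Vi} for work on nonvanishing in Hida families. Transcendence of Hecke eigenvalues in families was studied by Hida \cite{Hi2}, and linear independence of Kubota--Leopoldt functions by Angl\`es--Ranieri \cite{AR}. The recent preprint \cite{Jin} concerns central periods and the determination of eigenforms by fixed quadratic twists. Our method does not compare different local square classes, and it says nothing about central derivatives.

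The proof has three steps. First we use Kato's zeta elements to prove a zero--one law: a given relation holds either for almost all newforms or for almost none. The two alternatives are measured by the ranks of two modules over the Iwasawa algebra of $\mathrm{PGL}_2(\Z_p)$. Changing the prime $p$ reduces the question to level one and $p=2$, where the ranks are so small that one of them must be zero. Next we show that a Hida family without complex multiplication has too many Galois conjugates to lie in the exceptional set. Finally, a congruence with an Eisenstein series produces one family in which the relation fails, and this decides the alternative.

Several ingredients are borrowed. Zeta elements in completed homology were studied by Nakamura \cite{Na} and Colmez--Wang \cite{CW}. Lemma~\ref{lem:half} is a global counterpart of the local sign decomposition of Burungale--Kobayashi--Nakamura--Ota \cite{BKNO}, which suggested it. Removing primes from the level one at a time is the strategy of Khare--Wintenberger \cite{KW} and Newton--Thorne \cite{NT}. The multiplicity bounds are of the kind proved by Harris \cite{Ha}, Marshall \cite{Ma} and Fu \cite{Fu}. The link between Hecke fields and complex multiplication is due to Hida \cite{Hi1}.

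Section~\ref{sec:hida} treats Hida families and their Hecke fields. Zeta elements are introduced in Section~\ref{sec:zeta}, and the zero--one law is proved in Section~\ref{sec:law}. Section~\ref{sec:eis} contains the Eisenstein congruence, and Section~\ref{sec:main} the proofs of the main results.

\section{Central values in Hida families}\label{sec:hida}

\subsection{Relations}\label{subsec:rel}

We regard $\Qb$ as a subfield of $\C$ and of every $\Qb_p$. A \emph{newform} is cuspidal, normalized, of even weight and of trivial nebentypus. Its Hecke field $\Q(f)$ is totally real.

Throughout, $S$ is a finite set of odd primes, and $D_1,\dots,D_r$ are distinct odd fundamental discriminants, of the same sign and congruent modulo $8$. A prime $q\notin S$ is \emph{admissible} if $\chi_{D_1}(q)=\dots=\chi_{D_r}(q)\neq0$. A positive integer is admissible if its prime factors are. In particular, $2$ is admissible. If $f$ has admissible level, the twists $f\otimes\chi_{D_i}$ have a common root number, and we call $f$ \emph{even} if it is $+1$.

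By Shimura \cite{Sh}, there are periods $\Omega_f$ such that, for all $D$ of the sign of $D_1$, the number $L_D(f)/\Omega_f$ lies in $\Q(f)$ and is Galois-equivariant in $f$.

\begin{definition}
A \emph{relation} is a nonzero $P\in\Q[T_\ell:\ell\in S][X_1,\dots,X_r]$ that is homogeneous in the $X_i$ and divisible by $X_1$. Put $P(f):=P((t_\ell(f))_\ell;(L_{D_i}(f))_i)$. Let $\Sigma_P^0$ and $\Sigma_P^*$ be the sets of even newforms of admissible level with $P(f)=0$ and $P(f)\neq0$, respectively.
\end{definition}

Both sets are stable under $\Gal(\Qb/\Q)$. Note that $P(f)\ne0$ implies $L_{D_1}(f)\neq 0$, and hence that $f$ is even.

\subsection{$p$-adic $L$-functions}\label{subsec:Lp}

Let $\F$ be as in the Introduction. Thus $\I$ is a domain, finite and flat over $\Lambda=\cO[[\Gamma]]$, where $\Gamma=1+p\Z_p$. After enlarging $\cO$, we assume that $\overline\I:=\I\otimes_\cO\Qb_p$ is a domain. An arithmetic prime $\kappa:\overline\I\to\Qb_p$ of weight $k$ and character $\psi$ sends $[\gamma]$ to $\psi(\gamma)\gamma^{k-2}$. We only consider even $k\geq2$, and ``almost all $\kappa$'' means all but finitely many. A nonzero element of $\overline\I$ is nonzero at almost all $\kappa$. Either all the $\F_\kappa$ have complex multiplication (CM), or none does.

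Let $\theta:\Z_p^\times\to\I^\times$ be a critical character as in \cite[\S1.3]{CL}, and write $\kappa(\theta(z))=z^{k/2-1}\vartheta_\kappa(z)$. Then $\F_\kappa^\dagger$ is the newform attached to $\F_\kappa\otimes\vartheta_\kappa^{-1}$, and $\bt_\ell:=\theta(\ell)^{-1}\mathbf a_\ell$ satisfies $\kappa(\bt_\ell)=t_\ell(\F_\kappa^\dagger)$ for $\ell\nmid Np$. For almost all $\kappa$, the form $\F_\kappa^\dagger$ has root number $w_\F$ and its level is $N$ times an even power of $p$. Its twist by $\chi_D$ then has root number $w_\F\chi_D(-N)$.

Let $D$ be prime to $Np$. Restrict the two-variable $p$-adic $L$-function of $\F$ and $\chi_D$ to the central line, and divide by $\theta(|D|)$. By the interpolation formula (\cite{Ki}, \cite[Thm.~5.13]{GS}, \cite[\S I.14]{MTT}), the resulting element $\cL_D\in\I$ satisfies
\begin{equation}\label{eq:interp}
\kappa(\cL_D)=\lambda_\kappa\cdot L_D(\F_\kappa^\dagger)/\Omega_{\F_\kappa^\dagger}.
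\end{equation}
Here $\lambda_\kappa\in\Qb_p$ depends on $D$ only through its sign and $\chi_D(p)$, and is nonzero for almost all $\kappa$. The construction uses a nonzero $\I$-adic eigensymbol of the appropriate sign, and the ratios $\cL_D/\cL_{D_1}$ do not depend on its choice. It may be chosen so that $\lambda_{\kappa_0}\neq0$ at any prescribed $\kappa_0$ of weight $>2$. Applying \eqref{eq:interp} to the element $P((\bt_\ell);(\cL_{D_i}))$ of $\overline\I$ gives the following.

\begin{lemma}\label{lem:family}
Let $P$ be a relation, and suppose that $Np$ is admissible. Either $P(\F_\kappa^\dagger)=0$ for almost all $\kappa$, or $P(\F_\kappa^\dagger)\neq0$ for almost all $\kappa$. The second case occurs if $P(\F^\dagger_{\kappa_0})\neq0$ for one $\kappa_0$ of weight $>2$.
\end{lemma}

\subsection{Hecke fields}

Put $\Q_\infty:=\Q(\mu_{p^\infty})$ and $\Q_\infty(f):=\Q_\infty\cdot\Q(f)$. The next result is a weak form of Hida's theorem in \cite{Hi1}. We give a proof that avoids the finiteness, up to roots of unity, of Weil numbers of bounded degree over $\Q_\infty$. That finiteness fails when the extension varies, as the roots of $Y^2-(\zeta+\zeta^{-1})Y+\ell$ show. The use of short sums of roots of unity follows Stubley \cite{St}.

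\begin{proposition}\label{prop:hecke}
Suppose that, for each even $k\geq2$, the degree $[\Q_\infty(\F_\kappa^\dagger):\Q_\infty]$ is bounded as $\kappa$ runs over the arithmetic primes of weight $k$. Then $\F$ has CM.
\end{proposition}

\begin{proof}
The abstract group ring $\Qb_p[\Gamma]$ embeds in $\overline\I$. Fix $\ell\nmid Np$. Put $[\gamma]_k:=\gamma^{2-k}[\gamma]$, and let $A_k$ be the $\overline\Z[1/\ell]$-span of the $[\gamma]_k$. It is a copy of the group ring $\overline\Z[1/\ell][\Gamma]$.

\emph{Step 1: $\bt_\ell$ is integral over $A_k$.} Let $\kappa$ have weight $k$. By Deligne's bound, the minimal polynomial of $a_\ell(\F_\kappa^\dagger)$ over $\Q_\infty$ has bounded degree, and its coefficients are algebraic integers with bounded conjugates. Each coefficient $b$ is then a sum of boundedly many elements of $\pm\mu_{p^\infty}$. Indeed, write $b=\sum_{0\le i<p^{n-1}}b_i\zeta_{p^n}^i$ with $b_i\in\Z[\mu_p]$. The mean of $|b|^2$ over all conjugates is the sum of the means of the $|b_i|^2$, and each nonzero term is at least $1$.

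Hence there is one polynomial $Q(Y;Z_1,\dots,Z_s)$ over $\Z[1/\ell]$, monic in $Y$, such that $Q(\kappa(\bt_\ell);\boldsymbol\zeta_\kappa)=0$ for infinitely many $\kappa$ of weight $k$ and suitable $\boldsymbol\zeta_\kappa\in\mu_{p^\infty}^s$. The norm of $Q(\bt_\ell;Z)$ from $\I$ to $\Lambda$ is an integral power series $g$ in $Z_0-1,\dots,Z_s-1$, where $Z_0=[1+p]_k$. It vanishes at points of $\mu_{p^\infty}^{s+1}$ with infinitely many different first coordinates. By Monsky \cite[\S2]{Mo}, its zeros in $\mu_{p^\infty}^{s+1}$ form a finite union of cosets of subgroups defined by $\Z_p$-linear equations. Therefore
\[
g(U^{p^a},\xi_1U^{e_1},\dots,\xi_sU^{e_s})=0
\]
identically in $U$, for some $a\geq0$, $e_i\in\Z_p$ and $\xi_i\in\mu_{p^\infty}$. Identify $Z_0$ with $U^{p^a}$. Then a conjugate of $\bt_\ell$ over $\Lambda\otimes_\cO\Qb_p$ is a root of $Q(Y;(\xi_iU^{e_i})_i)$. Since $(U^{e_i})^{p^a}\in A_k$, the claim follows.

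\emph{Step 2: the minimal polynomial.} Let $R=\sum c_{i,\gamma}[\gamma]Y^i$ be the minimal polynomial of $\bt_\ell$ over $\Frac\Qb_p[\Gamma]$. The ring $A_k$ is integrally closed in this field, so $R\in A_k[Y]$. That is,
\begin{equation}\label{eq:int}
c_{i,\gamma}\gamma^{k-2}\in\overline\Z[1/\ell]\qquad\text{for all even }k\geq2.
\end{equation}
If $\sigma\in\Gal(\Qb/\Q)$ has cyclotomic character $u$, define an automorphism $\sigma_k$ of $A_k$ by $c[\gamma]_k\mapsto\sigma(c)[\gamma^u]_k$. For $\kappa$ of weight $k$ we have $\kappa\circ\sigma_k=\sigma\circ\kappa$. So if $\sigma$ fixes $\kappa(\bt_\ell)$, then $\kappa$ kills $(\sigma_kR)(\bt_\ell)$, and this element of $\overline\I$ is nonzero unless $\sigma_kR=R$. We use this twice.

First, a complex conjugation $\tau$ fixes every $\kappa(\bt_\ell)$. Thus $\tau_kR=R$, or
\begin{equation}\label{eq:conj}
\tau(c_{i,\gamma}\gamma^{k-2})=c_{i,\gamma^{-1}}\gamma^{2-k}.
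\end{equation}
Second, there are only finitely many polynomials $\sigma_kR$ with $\sigma\in\Gal(\Qb/\Q_\infty)$. Hence $c_{i,\gamma}\gamma^{k-2}$ belongs to the field $E_k$ of numbers lying in $\Q_\infty(\F_\kappa^\dagger)$ for almost all $\kappa$ of weight $k$. This field does not depend on $\ell$, and it is finite over $\Q_\infty$ by hypothesis. Choose a Galois CM number field $E\supset\Q(\mu_p)$ with $E_2E_4\subset E\Q_\infty$.

\emph{Step 3: conclusion.} Suppose that $c_{i,\gamma}\neq0$. Then $\beta:=\gamma^2$ lies in $E\Q_\infty$. It is integral away from $\ell$ by \eqref{eq:int}, and $\beta\cdot\tau(\beta)=1$ by \eqref{eq:conj}. Now assume that $\ell$ is unramified in $E$ with Frobenius $\tau$. Since $\Gal(E\Q_\infty/E)$ is pro-$p$ with $p$ odd, $\tau$ fixes every place of $E\Q_\infty$ above $\ell$. So $\beta$ has absolute value $1$ at all places. It is therefore a root of unity, and $\gamma=1$. Thus $R$ has constant coefficients, and $\bt_\ell\in\Qb_p$ for all such $\ell$.

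Let $V$ and $V'$ be the self-dual Galois representations of members of weights $2$ and $4$. By Chebotarev, their traces agree on the coset $\tau G_E$. If $\F$ has no CM, both are irreducible over $E$ by Ribet \cite{Ri}. They are not isomorphic over $E$, as their Hodge--Tate weights differ. Some element of $\Qb_p[G_E]$ then acts as $\tau^{-1}$ on $V$ and as $0$ on $V'$. This contradicts the equality of traces.
\end{proof}

\section{Zeta elements in completed homology}\label{sec:zeta}

In this section $p$ is any prime, including $2$ and $3$.

\subsection{Iwasawa modules}

Let $G:=\mathrm{PGL}_2(\Z_p)$, let $G_m$ be the kernel of reduction modulo $p^m$ (so $G_0=G$), and let $\cR:=\Z_p[[G]][1/p]$. All $\cR$-modules below are finitely generated. The group $H:=G_2$ is uniform. So $\Z_p[[H]]$ is a Noetherian domain, and the graded ring of $\FF_p[[H]]$ for its maximal ideal $\mathfrak n$ is a polynomial ring in three variables \cite[Ch.~7]{DDMS}. Define $\rk X$ as the rank of $X$ over $\Z_p[[H]]$ divided by $[G:H]$, and call $X$ \emph{torsion} if $\rk X=0$.

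For even $k\geq2$ and $m\geq0$, put
\[
W_k:=\Sym^{k-2}(\Qb_p^2)\otimes{\det}^{1-k/2},\qquad
W_{k,m}:=W_k\otimes\Qb_p[G/G_m],\qquad X_{k,m}:=W_{k,m}\otimes_\cR X.
\]
Sums over $k$ run over even integers.

\begin{lemma}\label{lem:rank}
Let $X$ be an $\cR$-module.
\begin{enumerate}
\item If $X$ is torsion, then $\sum_{k\leq x}\dim X_{k,m}=O(xp^{2m})$, uniformly in $x$ and $m$.
\item In general, $\sum_{k\leq x}|\dim X_{k,0}-(k-1)\rk X|=O(x)$.
\item If $p=2$, then $\rk X\in\frac1{12}\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $m\geq2$ and that $x$ is even. Over $H$, the module $X$ is a quotient of a finite sum of cyclic modules, each defined by one element $y\in\Z_p[[H]]$ with $y\not\equiv0\bmod p$. It suffices to bound the dimension $d_k$ of the kernel of such a $y$ on $W_k\otimes\Qb_p[H/G_m]$.

Let $\mathcal P$ be the space of functions $H\to\Q_p$ which, on each coset of $G_m$, are linear combinations of matrix coefficients of the $W_k$ with $k\leq x$. The kernel of $y$ on $\mathcal P$ has dimension $\sum_{k\leq x}(k-1)d_k$. Write the elements of $H$ as $\smallmat{1+p^2u_1}{p^2u_2}{p^2u_3}{1}$. After multiplication by $\det^{x/2-1}\equiv1\bmod p$, a function in $\mathcal P$ is on each coset a polynomial of degree $<x$ in the $u_i$. If it takes values in $\Z_p$, its Mahler expansion shows that its reduction factors through $H/G_n$, where $n=m+\lceil\log x/\log p\rceil$. Reducing a saturated lattice in the kernel, we get
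\[
\sum_{k\leq x}(k-1)d_k\leq\dim\FF_p[H/G_n]/(y)\leq\dim\FF_p[[H]]/\bigl((y)+\mathfrak n^{3p^n}\bigr)=O(p^{2n})=O(x^2p^{2m}).
\]
Here $(y)$ is a one-sided ideal, and the estimate is read off in the graded ring. Dyadic summation gives (1).

(2) The group $G$ has no nontrivial finite normal subgroup. So $\FF_p[[G]]$ is a prime ring \cite[Thm.~A]{AB}, and hence so is $\cR$. Its ring of fractions $\mathcal Q$ is then simple Artinian, and $\mathcal Q\otimes X^a\simeq\mathcal Q^b$ for some $a\geq1$ and $b=a\rk X$. Clearing denominators gives maps $\cR^b\to X^a$ and $X^a\to\cR^b$ with torsion cokernels. Now apply (1) and the right exactness of $X\mapsto X_{k,0}$.

(3) Let $U\subset G$ be the image of the group of matrices congruent to $\smallmat1*01$ modulo $4$. It is a pro-$2$ subgroup of index $12$. It is torsion-free, because an involution of $G$ has trace $0$ and these matrices have trace $\equiv2\bmod4$. So $\Z_2[[U]]$ is local Noetherian of finite global dimension. Its finitely generated modules have finite free resolutions, and their ranks over $\Z_2[[H]]$ are therefore multiples of $[U:H]$.
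\end{proof}

\subsection{Completed homology}

Let $N$ be prime to $p$, and suppose that $Np$ is admissible. Let $Y_m/\Q$ be the open modular curve of level $\Gamma_0(N)$ away from $p$, whose level at $p$ is the inverse image of $G_m$ in $\mathrm{GL}_2(\Z_p)$. Put
\[
M(N):=\Q_p\otimes\varprojlim_mH^1(Y_{m,\Qb},\Z_p(1))\simeq H^1(\Gamma_0(N),\cR).
\]
This $\cR$-module has commuting actions of $G_\Q$ and of the $T_\ell$ with $\ell\nmid Np$. Fix $\epsilon\in\{\pm1\}$. Let $M$ be the quotient of $M(N)$ by the images of the degeneracy maps from the $M(N/q)$, for primes $q\mid N$, and by the image of $w_N-\epsilon$. Here $w_N$ is the product of the local Atkin--Lehner involutions at the primes dividing $N$.

Let $\cN$ be the set of newforms of level $Np^a$, for any $a\ge0$, with $w_N$-eigenvalue $\epsilon$. For $f\in\cN$, let $V_f$ be the self-dual twist of its Galois representation over $\Qb_p$. Let $n_m(f)$ be the dimension of the $G_m$-invariants in its local component at $p$. The functor $H^1(\Gamma_0(N),-)$ is right exact in characteristic zero, because $\Gamma_0(N)$ is virtually free. So $M(N)_{k,m}=H^1(\Gamma_0(N),W_{k,m})$, and the Eichler--Shimura decomposition gives
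\begin{equation}\label{eq:ES}
M_{k,m}\simeq\mathrm{Eis}_{k,m}\oplus\bigoplus_{f\in\cN\text{ of weight }k}V_f^{\,n_m(f)}.
\end{equation}
The operator $T_\ell$ acts on the $f$-part by $t_\ell(f)$, and the Eisenstein part satisfies $\dim\mathrm{Eis}_{k,0}=O(1)$.

Put $\varrho:=\frac12\rk M$, and let $\nu_k$ be the number of forms in $\cN$ of level $N$ and weight $k$. By Lemma~\ref{lem:rank}(2),
\begin{equation}\label{eq:count}
\sum_{k\leq x}|\nu_k-(k-1)\varrho|=O(x).
\end{equation}
These forms have root number $(-1)^{k/2}\epsilon$. Hence all of them are even for $k$ in one class modulo $4$, and none is even for $k$ in the other.

Let $\eta$ be the restriction of $\chi_{D_1}$ to $G_{\Q_p}$, and put $\cH:=H^1(\Q_p,M\otimes\eta)$. Choose topological generators $g_1,\dots,g_s$ of $G_{\Q_p}$. For a $G_{\Q_p}$-module $X$, put $C(X):=X^s/\{(g_iv-v)_i:v\in X\}$. Evaluation of cocycles embeds $H^1(\Q_p,X)$ in $C(X)$. In particular $\cH$ is finitely generated over $\cR$.

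For $f\in\cN$ of weight $k$, put $\Phi_m(f):=\Hom_{G_\Q}(M_{k,m},V_f)$, a space of dimension $n_m(f)$. Fix a basis of the line $\mathrm{Fil}^0D_{\rm dR}(V_f\otimes\eta)$. Through the dual exponential map, each $\phi\in\Phi_m(f)$ defines a linear form
\[
b_\phi:\cH_{k,m}\longrightarrow H^1(\Q_p,M_{k,m}\otimes\eta)\xrightarrow{\ \phi\ }H^1(\Q_p,V_f\otimes\eta)\xrightarrow{\exp^*}\Qb_p.
\]

\subsection{Kato's classes}

Let $\cD$ be the set of fundamental discriminants $D$ such that $D/D_1$ is a square in $\Q_v$ for all $v\mid2Np\infty$. It contains $D_1,\dots,D_r$.

The paths $\{0,\infty\}$ define an element of $\varprojlim_nH^1(Y(Np^n)_{\Qb},\Z_p(1))$. For $\alpha\in\mathrm{SL}_2(\Z/N\Z)$, let $\delta_\alpha\in M$ be the image of its translate by $\alpha$ under the trace map. Since Manin symbols generate the homology relative to the cusps, the $\delta_\alpha$ generate $M$ over $\cR$. For $c\in\Z_p^\times$, let $h_c\in G$ be the class of $\smallmat c001$, and put
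\[
\mu_c:=(c^2-c[h_c])(c^2-c[h_c]^{-1})\in\cR.
\]

\begin{proposition}[Kato]\label{prop:kato}
There are classes $z(D,c,\alpha)\in\cH$, indexed by $D\in\cD$, integers $c\equiv1\bmod6Np^2D$ and $\alpha\in\mathrm{SL}_2(\Z/N\Z)$, with the following property. For each $f\in\cN$ of weight $k$ there is a nonzero linear form $e_f$ on $V_f$ such that
\begin{equation}\label{eq:kato}
b_\phi\bigl(w\otimes z(D,c,\alpha)\bigr)=\frac{L_D(f)}{\Omega_f}\cdot e_f\bigl(\phi(w\otimes\mu_c\delta_\alpha)\bigr)
\end{equation}
for all $D,c,\alpha,m$, all $\phi\in\Phi_m(f)$ and all $w\in W_{k,m}$.
\end{proposition}

\begin{proof}
We explain how to read this in \cite{Ka}; see also \cite[\S\S3.1--3.2]{Na}, which treats full level structure. The Beilinson elements ${}_{c,c}z_{L,L}\in K_2(Y(L))$, for $L=N|D|p^n$, are norm compatible \cite[Prop.~2.3]{Ka}. Take their Chern classes, twist by $\Z_p(-1)$ using the Weil pairing, and translate by $\alpha$. Then take the trace to $Y(Np^n)\otimes\Q(\mu_{|D|})$ and project to the $\chi_D$-component. This gives a class in $H^1(\Q,M\otimes\chi_D)$. We let $z(D,c,\alpha)$ be its localization at $p$, multiplied by $(D/D_1)^{1/2}\in\Q_p$.

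Expand $w$ in the monomial basis of $W_k$. By the definition in \cite[\S8.4]{Ka}, the image of the global class under $\phi(w\otimes-)$ is a combination of images of Kato's classes ${}_{c,c}z^{(p)}_{L,L}(k,t,j)$, with $t=k/2$ and $1\leq j\leq k-1$. The same combination of his modular symbols $\delta_{L,L}(k,j)$ is $\phi(w\otimes\delta_\alpha)$. Here is the formula we need. Project ${}_{c,c}z^{(p)}_{L,L}(k,t,j)$ to a twist $f\otimes\chi$, and apply $\exp^*$ and the period map. The component of sign $(-1)^{k-t-1}\chi(-1)$ is then the same component of the smoothed symbol $\delta_{L,L}(k,j)$, multiplied by $(2\pi i)^{k-t-1}$ and by the $L$-value at $t$ with the Euler factors at $L$ removed.

For $t=k-1$, this is \cite[Thms.~4.6 and 9.5]{Ka}. It extends to $1\le t\le k-1$ by the argument of \cite[\S\S13.9--13.10]{Ka}, as follows. The classes for the various $t$ are twists of one element of the cyclotomic Iwasawa cohomology of $f\otimes\chi_D$. That module is torsion-free of rank one \cite[Thm.~12.4]{Ka}. So the values at $t=k-1$, twisted by all characters of $p$-power conductor, identify the element with an explicit combination of the classes $\mathbf z_\gamma$ of \cite[Thm.~12.5(1)]{Ka}. That theorem then gives its values at every $t$.

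At $t=k/2$ the smoothing operator is $\mu_c$, because $c\equiv1\bmod ND$. The Euler factors at $D$ are trivial. Those at $Np$ are nonzero and independent of $D\in\cD$, and the sign is also independent of $D$. Thus \eqref{eq:kato} holds, with $e_f$ a nonzero multiple of the projection to an eigenline of complex conjugation.
\end{proof}

From now on, submodules of $\cH$ are stable under $\cR$ and under the $T_\ell$. Let $\cZ\subset\cH$ be the submodule generated by all the $z(D,c,\alpha)$.

\begin{lemma}\label{lem:half}
We have $\rk\cZ\leq\varrho$.
\end{lemma}

\begin{proof}
Put $C:=C(M\otimes\eta)$, so that $C_{k,0}=C(M_{k,0}\otimes\eta)$. Take $k$ in the class modulo $4$ for which the forms $f\in\cN$ of level $N$ are not even. Then $L_D(f)=0$ for all $D\in\cD$, by the functional equation. By \eqref{eq:kato}, the $f$-part of the image of $\cZ_{k,0}$ in $C_{k,0}$ lies in the kernel of $\exp^*$ on $H^1(\Q_p,V_f\otimes\eta)$.

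This kernel is a line. Indeed, $V_f\otimes\eta$ is crystalline with Frobenius eigenvalues of absolute value $p^{-1/2}$. So its $H^1$ has dimension $2$, the Bloch--Kato exponential is injective, and its dual $\exp^*$ is nonzero. Hence
\[
\dim C_{k,0}-\dim(C/\cZ)_{k,0}\leq\nu_k+O(1).
\]
Summing over these $k$, the result follows from Lemma~\ref{lem:rank}(2) and \eqref{eq:count}.
\end{proof}

\section{A zero--one law}\label{sec:law}

\subsection{Modules attached to a relation}

Keep $N,p,\epsilon$ as in Section~\ref{sec:zeta}. We say that an $\cR$-module $X$ \emph{dominates} a set $\Sigma$ of newforms if
\[
\sum_{f\in\Sigma\cap\cN\text{ of weight }k}n_m(f)\leq\dim X_{k,m}\qquad\text{for all }k,m.
\]
Fix an integer $c_0>1$ with $c_0\equiv1\bmod6Np^2D_1\cdots D_r$. Let $\cZ_1\subset\cZ$ be the submodule generated by the $z(D_1,c_0,\alpha)$, and put
\[
M_0:=M\Big/\sum_\alpha\cR\mu_{c_0}\delta_\alpha.
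\]
The module $M_0$ is torsion, since $\mu_{c_0}$ is a nonzero element of $\Z_p[[H]]$.

\begin{lemma}\label{lem:detect}
Let $\Sigma\subset\cN$ be a set of even forms of weight $k$. The kernel of the map
\[
\bigoplus_{f\in\Sigma}\Phi_m(f)\longrightarrow(\cZ_{k,m})^\vee,\qquad(\phi_f)\longmapsto\sum_fb_{\phi_f}
\]
has dimension at most $\dim(M_0)_{k,m}$. If $L_{D_1}(f)\neq0$ for all $f\in\Sigma$, the same holds with $\cZ_1$ in place of $\cZ$.
\end{lemma}

\begin{proof}
Distinct $f$ have distinct Hecke eigenvalues. So if $(\phi_f)$ is in the kernel, each $b_{\phi_f}$ vanishes on $\cZ_{k,m}$. Since $f$ is even, a theorem of Waldspurger (see \cite[Thm.~B]{FH}) provides $D\in\cD$ with $L_D(f)\neq0$. Apply \eqref{eq:kato} to this $D$, and let $c$ tend $p$-adically to $c_0$. It follows that $e_f\circ\phi_f$ factors through $(M_0)_{k,m}$. The map $(\phi_f)\mapsto\sum e_f\circ\phi_f$ is injective, by \eqref{eq:ES} and the irreducibility of $V_f$. This proves the first claim. For the second, take $D=D_1$ and $c=c_0$.
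\end{proof}

\begin{proposition}\label{prop:AB}
Let $P$ be a relation. Assume that $P=X_1$, or that $\cZ/\cZ_1$ is torsion. Then $\Sigma_P^0$ and $\Sigma_P^*$ are dominated by modules $X^0$ and $X^*$ with $\rk X^0+\rk X^*=\varrho$. For $\bullet\in\{0,*\}$, the number of forms in $\Sigma_P^\bullet\cap\cN$ of level $N$ and weight at most $x$ is
\[
\tfrac18x^2\rk X^\bullet+O(x).
\]
If $P=X_1$, then $\rk X^0=\rk(\cZ/\cZ_1)$.
\end{proposition}

\begin{proof}
Suppose first that $P=X_1$. If $L_{D_1}(f)=0$, then $b_\phi$ kills $\cZ_1$ by \eqref{eq:kato}. By Lemma~\ref{lem:detect} we may take $X^0=\cZ/\cZ_1\oplus M_0$ and $X^*=\cZ_1\oplus M_0$.

Now suppose that $\cZ/\cZ_1$ is torsion. Let $\cN^*:=\{f\in\cN:L_{D_1}(f)\neq0\}$. For a function $F:\cN^*\to\Qb_p$, let $\cG_F\subset\cZ^2$ be the submodule of pairs $(z,z')$ such that
\[
b_\phi(w\otimes z')=F(f)\,b_\phi(w\otimes z)
\]
for all $f\in\cN^*$ and all $m,\phi,w$. Call $F$ \emph{rational} if $\cZ/\mathrm{pr}_1\cG_F$ is torsion.

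Rational functions form a $\Q$-algebra. For sums, $\mathrm{pr}_1\cG_{F+F'}$ contains $\mathrm{pr}_1\cG_F\cap\mathrm{pr}_1\cG_{F'}$. For products, the pairs $(z,z')\in\cG_F$ with $z'\in\mathrm{pr}_1\cG_{F'}$ form a submodule of $\cG_F$ with torsion quotient, and their first coordinates lie in $\mathrm{pr}_1\cG_{FF'}$.

The function $t_\ell$ is rational for $\ell\in S$, as the pairs $(z,T_\ell z)$ show. The function $L_{D_i}/L_{D_1}$ is rational, as the pairs $(z(D_1,c_0,\alpha),z(D_i,c_0,\alpha))$ show. So $F(f):=P(f)/L_{D_1}(f)^d$ is rational, where $d$ is the degree of $P$ in the $X_i$. Put $\cZ':=\mathrm{pr}_1\cG_F$ and $\cZ'':=\mathrm{pr}_2\cG_F$.

If $F(f)=0$, then $b_\phi$ kills $\cZ''$. If $F(f)\neq0$ and $b_\phi$ kills $\cZ''$, then $b_\phi$ kills $\cZ'$. By Lemma~\ref{lem:detect} we may therefore take
\[
X^0=\cZ/\cZ''\oplus\cZ/\cZ_1\oplus M_0,\qquad X^*=\cZ''\oplus\cZ/\cZ'\oplus M_0.
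\]

In both cases $\rk X^0+\rk X^*=\rk\cZ$, which is at most $\varrho$ by Lemma~\ref{lem:half}. The even forms of level $N$ in $\cN$ have weights in one class modulo $4$. So Lemma~\ref{lem:rank}(2) bounds each of the two counts above by $\frac18x^2\rk X^\bullet+O(x)$. Their sum is $\frac18x^2\varrho+O(x)$ by \eqref{eq:count}. This forces all the asserted equalities.
\end{proof}

\subsection{Reduction to level one}

\begin{definition}
A set $\Sigma$ of newforms is \emph{negligible} if it is dominated by a torsion module for every triple $(N,p,\epsilon)$ with $p\nmid N$ and $Np$ admissible.
\end{definition}

By Lemma~\ref{lem:rank}(1), a negligible set has $O(x)$ members of a given admissible level and weight at most $x$.

\begin{theorem}\label{thm:law}
Let $P$ be a relation. Assume that $P=X_1$, or that $\Sigma^0_{X_1}$ is negligible. Then one of $\Sigma_P^0$ and $\Sigma_P^*$ is negligible.
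\end{theorem}

\begin{proof}
If $\Sigma^0_{X_1}$ is negligible, Proposition~\ref{prop:AB} for $X_1$ shows that $\cZ/\cZ_1$ is torsion for every $(N,p,\epsilon)$. So that proposition applies to $P$ in both cases.

Take $N=1$, $p=2$ and $\epsilon=1$. Then $\varrho=\frac1{12}$, because $\dim S_k(\mathrm{SL}_2(\Z))=k/12+O(1)$. By Lemma~\ref{lem:rank}(3), one of $X^0$ and $X^*$ is torsion. Let $\Sigma$ be the corresponding set. It has $O(x)$ members of level $1$ and weight at most $x$.

Suppose that the same bound holds at an admissible level $N$, and let $p\nmid N$ be any admissible prime. By Proposition~\ref{prop:AB}, the module dominating $\Sigma$ for $(N,p,\epsilon)$ is torsion, for both values of $\epsilon$. A form of level $Np^a$ has $n_a(f)\geq1$, so Lemma~\ref{lem:rank}(1) gives the bound at level $Np^a$. By induction on the number of prime factors, the bound holds at every admissible level, and $\Sigma$ is negligible.
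\end{proof}

\begin{proposition}\label{prop:generic}
Let $\F$ be a Hida family without CM, with $Np$ admissible. A negligible Galois-stable set $\Sigma$ cannot contain $\F_\kappa^\dagger$ for almost all $\kappa$.
\end{proposition}

\begin{proof}
Suppose that it does, and fix $k$. Let $\kappa$ have weight $k$ and character of conductor $p^m$, with $m$ large, and put $f:=\F^\dagger_\kappa$. The local component of $f$ at $p$ is a principal series $\pi(\xi,\xi^{-1})$ with $\xi|_{\Z_p^\times}=\vartheta_\kappa$, of conductor $p^m$. So every conjugate $f^\sigma$ lies in $\Sigma$ and has $n_m(f^\sigma)\geq p^m$. Lemma~\ref{lem:rank}(1) gives $[\Q(f):\Q]=O(p^m)$.

An automorphism fixing $f$ sends $\vartheta_\kappa$ to $\vartheta_\kappa^{\pm1}$. Hence $\Q(f)$ contains the maximal real subfield of $\Q(\mu_{p^{m-1}})$. It follows that $[\Q_\infty(f):\Q_\infty]$ is bounded in terms of $k$. This contradicts Proposition~\ref{prop:hecke}.
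\end{proof}

\section{Eisenstein congruences}\label{sec:eis}

To decide between the two cases of Theorem~\ref{thm:law}, we need one ordinary form at which the relation fails. Let $k=2j\geq4$ with $(-1)^jD_1>0$, and let $E_k$ be the Eisenstein series of level one with $a_1=1$. Define $t_\ell(E_k)$, $L_D(E_k)$ and $P(E_k)$ by the same formulas as for newforms.

\begin{lemma}\label{lem:eis}
Let $P$ be a relation. Then $P(E_k)\neq0$ for all large $k$ as above.
\end{lemma}

\begin{proof}
We have $t_\ell(E_k)=\ell^j+\ell^{1-j}$. By the functional equation,
\[
L_D(E_k)=|D|^{1/2}L(\chi_D,j)L(\chi_D,1-j)=c_j\,|D|^jL(\chi_D,j)^2,
\]
where $c_j\neq0$ is independent of $D\in\{D_1,\dots,D_r\}$. Consider
\[
Z(s):=P\bigl((\ell^s+\ell^{1-s})_{\ell\in S};(|D_i|^sL(\chi_{D_i},s)^2)_i\bigr).
\]
For a suitable integer $n$, the function $n^{-s}Z(s)$ is a convergent Dirichlet series. If it is formally nonzero, it has no large real zeros. We check this by treating the $x_\ell=\ell^{-s}$ as independent variables.

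By the independence of characters and Dirichlet's theorem, there are primes $q_1,\dots,q_r$, outside $S$ and prime to the $D_i$, such that the matrix $(\chi_{D_i}(q_h))$ is invertible. Set $x_\ell=0$ unless $\ell\in S$, $\ell\mid D_1\cdots D_r$, or $\ell$ is one of the $q_h$. Put $y_h:=(1+x_{q_h})/(1-x_{q_h})$. Up to a common factor, the variable $X_i$ is then replaced by $u_i\prod_hy_h^{\chi_{D_i}(q_h)}$, where $u_i$ is a nonzero rational function of the remaining variables. These $r$ monomials in the $y_h$ are algebraically independent over the field of the remaining variables. The elements $x_\ell^{-1}+\ell x_\ell$ are algebraically independent over $\Q$. So $Z$ is formally nonzero.
\end{proof}

The congruence below is of the type found by Mazur, Stevens, Vatsal and Heumann--Vatsal \cite{HV}. We prove the case that we use.

\begin{proposition}\label{prop:example}
Let $P$ be a relation. There are distinct admissible primes $p\geq5$ and $q$, and a $p$-ordinary newform $f$ of level $q$ and weight $k>2$, such that $P(f)\neq0$.
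\end{proposition}

\begin{proof}
Fix $k=2j$ with $P(E_k)\neq0$. Let $p\equiv1\bmod kD_1\cdots D_r$ be a large prime. Let $q\equiv1\bmod D_1\cdots D_r$ be a large prime of order $k$ modulo $p$. Both primes are admissible, and $q^j\equiv-1\bmod p$. Put
\[
E':=E_k+E_k|w_q=E_k(z)+q^jE_k(qz).
\]
Then $L_{D_i}(E')=2L_{D_i}(E_k)$. Both constant terms of $E'$ vanish modulo $p$, and $E'$ is congruent to the eigenform $E_k(z)-E_k(qz)$. By the Deligne--Serre lemma, there is a normalized eigenform $f\in S_k(\Gamma_0(q))$ with $f\equiv E'$ modulo the prime above $p$. Let $\FF$ be the residue field. No cuspidal eigenform of level one satisfies this congruence for large $p$, so $f$ is new. It is ordinary, as $a_p(f)\equiv1$.

\emph{Cycles.} For $F\in M_k(\Gamma_0(q))$, let $[F]\in H^1(\Gamma_0(q),\Sym^{k-2}\C^2)$ be its Eichler--Shimura class. For $D\in\{D_1,\dots,D_r\}$ there is a $p$-integral homology class $\xi_D$ on $Y_0(q)$ such that
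\begin{equation}\label{eq:cycle}
\langle[F],\xi_D\rangle=(j-1)!\,(-2\pi i)^{-j}\sqrt D\,L(F,\chi_D,j)\qquad\text{for all }F.
\end{equation}
To construct it, start with the relative cycle $\sum_a\chi_D(a)\{a/|D|,\infty\}\otimes(z-a/|D|)^{j-1}$. Move an endpoint to $\infty$, and let $v\in\{1,q\}$ be its width. The coefficient becomes a multiple $Q$ of some $(z-b)^{j-1}$. Since $j\leq k-2<p-1$, there is a $p$-integral polynomial $B$ of degree $j$ with $\int_z^{z+v}B=\int_b^zQ$. Truncate the path at a point $z_1$ and subtract $[z_1,z_1+v]\otimes B$. Doing this at every endpoint gives a closed cycle. The integral of $F$ over it is the finite part of the Mellin integral at $s=j$, which is \eqref{eq:cycle}.

The class $[E_k]$ is rational, because it spans its Hecke eigenspace and its constant term is rational. So for large $p$, the class $[E']$ is $p$-integral and the numbers $\langle[E'],\xi_{D_i}\rangle$ are $p$-adic units. Its reduction is parabolic, since the constant terms vanish modulo $p$. Complex conjugation acts on it by $-1$, since Galois acts on it through $\Q_p(1-k)$.

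\emph{Multiplicity one.} Let $\mathfrak m$ be the ideal generated by $U_q-q^{k-1}$ and the $T_\ell-1-\ell^{k-1}$ for $\ell\nmid pq$. Put $V:=H^1_{\rm par}(\Gamma_0(q),\Sym^{k-2}\FF^2)[\mathfrak m]$. Its Galois constituents are $1$ and $\omega^{1-k}$, where $\omega$ is the cyclotomic character modulo $p$. We have $k<p-1$ and $p\nmid q(q-1)$. By Faltings--Jordan \cite{FJ}, parabolic cohomology modulo $p$ is then Fontaine--Laffaille, compatibly with the Hecke action, and the last step of its filtration is $S_k(\Gamma_0(q),\FF)$. So $\omega^{1-k}$ occurs in $V$ with multiplicity $\dim S_k(\Gamma_0(q),\FF)[\mathfrak m]$.

This dimension is $1$. Indeed, a form in this space with $a_1=0$ has $a_n=0$ for all $n$ prime to $p$. It is killed by the theta operator, and so is zero since $0<k<p$. Hence the $(-1)$-eigenspace of complex conjugation on $V$ is a line.

Let $[f]^-$ be a primitive integral eigenclass of sign $-1$ attached to $f$. By the above, its reduction is a unit multiple of that of $[E']$. The relative class of $\xi_D$ is an eigenvector for complex conjugation. Its sign is $-1$, because it pairs nontrivially with the reduction of $[E']$. By \eqref{eq:cycle}, the points $[L_{D_1}(f):\dots:L_{D_r}(f)]$ and $[L_{D_1}(E_k):\dots:L_{D_r}(E_k)]$ therefore have the same reduction. Also $t_\ell(f)\equiv t_\ell(E_k)$ for $\ell\in S$. The second point is rational and independent of $p$, and $P(E_k)\neq0$. So $P(f)\neq0$ for large $p$.
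\end{proof}

\section{Main results}\label{sec:main}

\begin{theorem}\label{thm:main}
For every relation $P$, the set $\Sigma_P^0$ is negligible.
\end{theorem}

\begin{proof}
Let $f$, $p$ and $q$ be as in Proposition~\ref{prop:example}. Let $\F$ be the $p$-adic Hida family through $f$, with the critical character chosen so that $\F_{\kappa_0}^\dagger=f$. The family has no CM, because $f$ is Steinberg at $q$. By Lemma~\ref{lem:family}, almost all of its members lie in $\Sigma_P^*$. By Proposition~\ref{prop:generic}, the set $\Sigma_P^*$ is not negligible. Now apply Theorem~\ref{thm:law}, first to $X_1$ and then to $P$.
\end{proof}

Both theorems of the Introduction use the following reduction. Let $P$ be nonzero and homogeneous in the $X_i$, with coefficients in $\C$ or $\Qb_p$. Write $P=\sum c_hP_h$, with the $c_h$ linearly independent over $\Qb$ and the $P_h$ nonzero and defined over $\Qb$. If $P$ vanishes at the algebraic point $((t_\ell(f))_\ell;(L_{D_i}(f)/\Omega_f)_i)$, then so does $P_1$. The product of $X_1$ and the conjugates of $P_1$ is therefore a relation $\widetilde P$ with $\widetilde P(f)=0$ for all such $f$.

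\begin{proof}[Proof of Theorem~\ref{thm:B}]
The level $N$ is admissible. The forms to be counted lie in $\Sigma^0_{\widetilde P}$, which is negligible by Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Suppose that the conclusion fails. Then $P((\bt_\ell)_{\ell\in S};\cL_{D_1},\dots,\cL_{D_r})=0$ for some distinct $D_i\in\cD$, some finite set $S$ of primes not dividing $2Np$, and some nonzero $P$ over $\Qb_p$ that is homogeneous in the $X_i$. For these data $Np$ is admissible. Almost all $\F_\kappa^\dagger$ are even, since $\chi_{D_1}(-N)=w_\F$. By \eqref{eq:interp}, almost all of them lie in $\Sigma^0_{\widetilde P}$. This contradicts Theorem~\ref{thm:main} and Proposition~\ref{prop:generic}.
\end{proof}

\begin{remark}
The hypothesis on CM is needed, since a CM family has $\bt_\ell=0$ at the inert primes. If $w_\F=1$ and $K$ is as in \cite{CL}, Theorem~\ref{thm:A} applies with $D_1=1$ to $\F$ and to its twist by $\chi_{-D_K}$. It then gives $L_K(\F_\kappa^\dagger,k/2)\neq0$ for almost all $\kappa$. By \cite[\S5]{CL}, this special case yields \cite[Conj.~9.5]{LV} for families without CM, under the hypotheses of \cite{CL}.
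\end{remark}

We end with two applications. Both use the fact that, for a nonzero homogeneous $Q(Y_1,\dots,Y_r)$, the product $\prod Q(\pm Y_1,\dots,\pm Y_r)$ over all signs is a nonzero homogeneous polynomial in the $Y_i^2$.

\begin{corollary}
Let $D_1,\dots,D_r$ be as in \S\ref{subsec:rel}, and let $Q\in\C[Y_1,\dots,Y_r]$ be nonzero and homogeneous. Consider the eigenforms $g=\sum c(n)q^n$, up to scalars, in Kohnen's spaces $S^+_{j+1/2}(\Gamma_0(4))$ with $j\leq x$ and $(-1)^jD_1>0$. Only $O(x)$ of them satisfy
\[
Q\bigl(|D_1|^{-j/2}c(|D_1|),\dots,|D_r|^{-j/2}c(|D_r|)\bigr)=0.
\]
\end{corollary}

\begin{proof}
Let $f$ be the Shimura lift of $g$, a newform of level one. By the Kohnen--Zagier formula \cite{KZ}, the number $|D|^{-j}c(|D|)^2$ equals $L_D(f)/|D|$ times a nonzero factor independent of $D$. Apply Theorem~\ref{thm:B}.
\end{proof}

\begin{corollary}
Let $\F$ be a Hida family without CM and with $w_\F=-1$. Let $K_1,\dots,K_r$ be distinct imaginary quadratic fields in which all primes dividing $2Np$ split. Let $\tau_1,\dots,\tau_r\in\Z[T_\ell:\ell\nmid2Np]$ be polynomials, not all zero. For $\kappa$ of weight $2$, let $y_{\kappa,i}$ be the Heegner point over $K_i$ on the abelian variety $A_\kappa$ of $\F_\kappa^\dagger$. Then $\sum_i\tau_iy_{\kappa,i}$ has infinite order for all but finitely many of the $\kappa$ with $L'(\F_\kappa^\dagger,1)\neq0$.
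\end{corollary}

\begin{proof}
Let $D_i$ be the discriminant of $K_i$, and let $f=\F_\kappa^\dagger$ have root number $-1$ and $L'(f,1)\neq0$. By Kolyvagin--Logachev \cite{KL}, the space $A_\kappa(\Q)\otimes\Q$ is a line over $\Q(f)$. It contains the $y_{\kappa,i}$; let $x_i$ be their coordinates in a basis. By the Gross--Zagier formula \cite{GZ}, we have $x_i^2=c_f\,L_{D_i}(f)$ with $c_f\neq0$ independent of $i$. So $\sum\tau_iy_{\kappa,i}=0$ implies $P(f)=0$ for a fixed relation $P$. By Theorem~\ref{thm:A} and \eqref{eq:interp}, this holds for only finitely many $\kappa$.
\end{proof}

\begin{thebibliography}{BKNO}
\small
\bibitem[AR]{AR} B.~Angl\`es and G.~Ranieri, \emph{On the linear independence of $p$-adic $L$-functions modulo $p$}, arXiv:0903.4350.
\bibitem[AB]{AB} K.~Ardakov and K.~A.~Brown, \emph{Primeness, semiprimeness and localisation in Iwasawa algebras}, Trans. Amer. Math. Soc. 359 (2007).
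\bibitem[BKNO]{BKNO} A.~Burungale, S.~Kobayashi, K.~Nakamura and K.~Ota, \emph{A local sign decomposition for symplectic self-dual Galois representations of rank two}, arXiv:2508.17776.
\bibitem[CL]{CL} F.~Castella and M.~Longo, \emph{Big Heegner points and special values of $L$-series}, arXiv preprint, December 2014.
\bibitem[CW]{CW} P.~Colmez and S.~Wang, \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson--Kato}, arXiv preprint, 2021.
\bibitem[DDMS]{DDMS} J.~Dixon, M.~du Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge, 1999.
\bibitem[FJ]{FJ} G.~Faltings and B.~Jordan, \emph{Crystalline cohomology and $\mathrm{GL}(2,\Q)$}, Israel J. Math. 90 (1995).
\bibitem[FH]{FH} S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$}, Ann. of Math. 142 (1995).
\bibitem[Fu]{Fu} W.~Fu, \emph{Sharp bounds on multiplicities of Bianchi modular forms}, Ann. of Math. 200 (2024).
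\bibitem[Gr]{Gr} R.~Greenberg, \emph{Elliptic curves and $p$-adic deformations}, CRM Proc. Lecture Notes 4 (1994).
\bibitem[GS]{GS} R.~Greenberg and G.~Stevens, \emph{$p$-adic $L$-functions and $p$-adic periods of modular forms}, Invent. Math. 111 (1993).
\bibitem[GZ]{GZ} B.~Gross and D.~Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986).
\bibitem[Ha]{Ha} M.~Harris, \emph{$p$-adic representations arising from descent on abelian varieties}, Compositio Math. 39 (1979); correction, 121 (2000).
\bibitem[HV]{HV} J.~Heumann and V.~Vatsal, \emph{Modular symbols, Eisenstein series, and congruences}, J. Th\'eor. Nombres Bordeaux 26 (2014).
\bibitem[Hi1]{Hi1} H.~Hida, \emph{Hecke fields of analytic families of modular forms}, J. Amer. Math. Soc. 24 (2011).
\bibitem[Hi2]{Hi2} H.~Hida, \emph{Transcendence of Hecke operators in the big Hecke algebra}, Duke Math. J. 163 (2014).
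\bibitem[Ho]{Ho} B.~Howard, \emph{Central derivatives of $L$-functions in Hida families}, Math. Ann. 339 (2007).
\bibitem[IS]{IS} H.~Iwaniec and P.~Sarnak, \emph{The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros}, Israel J. Math. 120 (2000).
\bibitem[Ji]{Jin} S.~Jin, \emph{Zagier's central period conjecture and determination of eigenforms by fixed quadratic twists}, arXiv:2612.28377.
\bibitem[Ka]{Ka} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem[KW]{KW} C.~Khare and J.-P.~Wintenberger, \emph{Serre's modularity conjecture (I)}, Invent. Math. 178 (2009).
\bibitem[Ki]{Ki} K.~Kitagawa, \emph{On standard $p$-adic $L$-functions of families of elliptic cusp forms}, Contemp. Math. 165 (1994).
\bibitem[KZ]{KZ} W.~Kohnen and D.~Zagier, \emph{Values of $L$-series of modular forms at the center of the critical strip}, Invent. Math. 64 (1981).
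\bibitem[KL]{KL} V.~Kolyvagin and D.~Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. 1 (1990).
\bibitem[LV]{LV} M.~Longo and S.~Vigni, \emph{Quaternion algebras, Heegner points and the arithmetic of Hida families}, Manuscripta Math. 135 (2011).
\bibitem[Ma]{Ma} S.~Marshall, \emph{Bounds for the multiplicities of cohomological automorphic forms on $\mathrm{GL}_2$}, Ann. of Math. 175 (2012).
\bibitem[MTT]{MTT} B.~Mazur, J.~Tate and J.~Teitelbaum, \emph{On $p$-adic analogues of the conjectures of Birch and Swinnerton-Dyer}, Invent. Math. 84 (1986).
\bibitem[Mo]{Mo} P.~Monsky, \emph{On $p$-adic power series}, Math. Ann. 255 (1981).
\bibitem[Na]{Na} K.~Nakamura, \emph{Zeta morphisms for rank two universal deformations}, arXiv:2006.13647.
\bibitem[NT]{NT} J.~Newton and J.~Thorne, \emph{Symmetric power functoriality for holomorphic modular forms}, Publ. Math. IH\'ES 134 (2021).
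\bibitem[PS]{PS} R.~Pollack and V.~Serban, \emph{Non-vanishing of critical $L$-values in Hida families}, arXiv:2208.02769.
\bibitem[Ri]{Ri} K.~Ribet, \emph{Galois representations attached to eigenforms with Nebentypus}, Lecture Notes in Math. 601 (1977).
\bibitem[Sh]{Sh} G.~Shimura, \emph{On the periods of modular forms}, Math. Ann. 229 (1977).
\bibitem[St]{St} E.~Stubley, \emph{Classical forms of weight one in ordinary families}, arXiv:2111.04834.
\bibitem[Vi]{Vi} S.~Vigni, \emph{Analytic rank one propagation in Hida families}, arXiv:2608.13145.
\end{thebibliography}

\end{document}
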